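\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\meta}{Mp(n,\mb R)}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\sig}{{\rm sig}\,}
\newcommand{\rk}{{\rm rk}}
\newcommand{\gr}{{\rm gr}\,}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\hf}{\tfrac12}
\begin{document}
\title{Signatures of Irreducible Representations and Tensor Products of the Oscillator Representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\omega_{p,q}$ be the tensor product of $p$ copies of the oscillator representation of $\meta$ and $q$ copies of its dual. For $p+q=2n+1$, H.~He used the matrix coefficients of $\omega_{p,q}$ to decompose the odd $L^2$ functions and to attach a signature to each genuine tempered representation. We define a signature for every irreducible admissible representation and every value of $p+q$, and prove that two inequalities on it decide whether the representation occurs in $\omega_{p,q}$. This determines the first occurrence in every Witt tower of real orthogonal groups. The signature is read from the Langlands parameter and from the growth of the $K$-types of a smaller representation. In the tempered case we give it in closed form. We then find the closure in $L^2(\meta)$ of the matrix coefficients of $\omega_{p,q}$ for all $p+q\geq 2n+1$, which is the whole range where they are square integrable.
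\end{abstract}

\section{Introduction}
Every irreducible representation of the metaplectic group is a quotient of a tensor product of oscillator representations and their duals. A basic problem in Howe duality is to find how many factors of each kind are needed.

Let $G=\meta$ be the double cover of the real symplectic group of rank $n$, with kernel $\{1,\epsilon\}$. Let $\omega$ be its oscillator representation and put
$$\omega_{p,q}=(\otimes^p\omega)\otimes(\otimes^q\omega^*),\qquad m=p+q .$$
Let $\mc P_{p,q}$ be the polynomials in the Fock model, and $\mc M_{p,q}$ the span of their matrix coefficients. All representations $\pi$ of $G$ are assumed to satisfy $\pi(\epsilon)=(-1)^m$. An irreducible admissible $\pi$ {\bf occurs} in $\omega_{p,q}$ if its Harish-Chandra module is a quotient of $\mc P_{p,q}$. Equivalently, its theta lift to $O(p,q)$ is nonzero.

He \cite{he} studied the case $m=2n+1$. He proved that the spaces $\mc M_{p,q}$, with $p$ of a fixed parity, form an orthogonal decomposition of the odd part of $L^2(G)$, and that the genuine tempered dual splits accordingly. Explicit descriptions of the occurring representations are known for $q=0$ \cite{kav}, for $m=2n,2n+1,2n+2$ \cite{mo,ab,paul} and for $m=4$ \cite{fan}. Li \cite{li} treated sufficiently regular discrete series. Nilpotent invariants give some necessary and some sufficient conditions \cite{zhu}, and the conservation relations \cite{sz} compare different pairs $(p,q)$. Sakellaridis \cite{sa} expressed the Plancherel decomposition of $\omega_{p,q}$ by integrals of matrix coefficients.

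The results closest to ours concern other groups. For tempered representations of real unitary groups, Atobe \cite{at} found the occurrence criterion using the Gan-Gross-Prasad conjecture, and Ichino \cite{ich} identified the lifts. Over $p$-adic fields the problem was solved by Atobe-Gan \cite{ag} for tempered representations and by Baki\'c-Hanzer \cite{bh} in general. For $\meta$ and general $(p,q)$ we know of no earlier criterion, even for the discrete series.

To state our results we recall the Langlands classification, with Vogan's final data \cite{vo84,ab,paul}. An irreducible $\pi$ is the Langlands quotient of a representation induced from $GL(1)^k\times GL(2)^l\times Mp(v,\mb R)$. For odd $m$ the $GL$ factors are twisted by a fixed genuine unitary character. We regard the inducing data as a collection of {\bf blocks} $\beta$, each with one or two {\bf entries} and a signature $\sig\beta$.
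\begin{enumerate}
\item A {\it real} block is a character $\sgn^e|\cdot|^a$ of $GL(1,\mb R)$. Its entry is $a$, and $\sig\beta=(1,1)$.
\item A {\it complex} block is a relative discrete series of $GL(2,\mb R)$, or a limit of such, with infinitesimal character $(a,b)$, $a-b\in\mb Z_{\geq0}$. Its entries are $a,b$, and $\sig\beta=(2,2)$.
\item The limit of discrete series of $Mp(v,\mb R)$ gives $v$ {\it imaginary} blocks $(a_i,\eta_i)$. Here $\eta_i=\pm1$, and $0\leq a_1\leq\dots\leq a_v$ lie in $\frac m2+\mb Z$. The Harish-Chandra parameter is $\sum\eta_ia_ie_i$, and the positive roots are $2\eta_ie_i$ and $\eta_ie_i\pm e_k$ for $k<i$. The entry is $a_i$. We put $\sig\beta=(2,0)$ if $\eta_i=1$, and $\sig\beta=(0,2)$ if $\eta_i=-1$.
\end{enumerate}
The entries, up to sign, form the infinitesimal character. Call an entry $x$ {\bf small} if
$$x\in\tfrac m2+\mb Z\qquad\mbox{and}\qquad |x|<\hf|m-2n-1| .$$
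A block is small if all its entries are. All other entries and blocks are {\bf large}. Delete the large blocks of $\pi$, and multiply each remaining real block by $\sgn$ once for every imaginary block deleted. This defines an irreducible representation $\pi^\flat$ of a smaller metaplectic group.

Let $K=\widetilde{U(n)}$. As $\mu=(\mu_1\geq\dots\geq\mu_n)$ runs over the $K$-types of $\pi$, let $\rk^+(\pi)$ be the number of coordinates that are unbounded above, and $\rk^-(\pi)$ the number that are unbounded below. Define the {\bf signature} of $\pi$ relative to $m$ by
$$(p_\pi,q_\pi)=\sum_{\beta\ large}\sig\beta+\big(\rk^+(\pi^\flat),\ \rk^-(\pi^\flat)\big).$$

\begin{thm}[Occurrence]\label{main}
Let $\pi$ be any irreducible admissible representation of $\meta$.
\begin{enumerate}
\item If $m\geq2n+1$, then $\pi$ occurs in $\omega_{p,q}$ if and only if $p\geq 2n-q_\pi$ and $q\geq 2n-p_\pi$.
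\item If $m\leq2n$, then $\pi$ occurs in $\omega_{p,q}$ if and only if $p\geq p_\pi$ and $q\geq q_\pi$.
\end{enumerate}
\end{thm}
For $m=2n+1$ no entry is small, and $\pi$ occurs exactly for $(p_\pi+1,q_\pi)$ and $(p_\pi,q_\pi+1)$. This is the dichotomy of Adams and Barbasch \cite{ab}. For tempered $\pi$, these two pairs form the signature defined in \cite{he}.

\begin{thm}[Tempered Signatures]\label{temp}
Let $\pi$ be tempered, with imaginary blocks $(a_i,\eta_i)$, $1\leq i\leq v$, of which the first $j$ are small. Let $v_\pm$ be the number of $\eta_i$ equal to $\pm1$. Put $h_0=0$ and $h_i=\eta_1+\dots+\eta_i$. Then
$$p_\pi=n-v+2v_+-\max_{0\leq i\leq j}h_i,\qquad q_\pi=n-v+2v_-+\min_{0\leq i\leq j}h_i .$$
\end{thm}
These extrema play the part of the cancellation of signs in Atobe's criterion.

Let $L^2(G)_m$ be the space of $L^2$ functions with $f(\epsilon g)=(-1)^mf(g)$. Let $L^2_m(r,s)$ be the part of its Plancherel decomposition carried by the tempered representations of signature $(r,s)$. These spaces are mutually orthogonal and invariant under left and right translations.

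\begin{thm}[Orthogonal Decomposition]\label{l2}
For every $(p,q)$ with $m\geq2n+1$, the closure of $\mc M_{p,q}$ in $L^2(G)$ is
$$cl(\mc M_{p,q})=\bigoplus_{r\geq 2n-q,\ s\geq 2n-p}L^2_m(r,s).$$
\end{thm}
For $m=2n+1$ the right side is $L^2_m(p-1,q)\oplus L^2_m(p,q-1)$. Summing over $p$ of either parity gives the two decompositions of \cite{he}.

\begin{cor}\label{dscor}
Let $m\geq 2n+1$. A discrete series representation is a subrepresentation of $\omega_{p,q}$ if and only if
$$2v_+-p\leq h_i\leq q-2v_-\qquad(0\leq i\leq j).$$
\end{cor}

When all entries are small, we prove Theorem \ref{main} with He's description of $\mc M_{p,q}$ by functions on $U(2n)/O(2n)$ and with the moment maps (Section 3). A large entry can be moved toward infinity without affecting occurrence, and its block can then be removed (Section 4). There we prove only one implication directly and obtain the converse by counting. Section 5 completes Theorems \ref{main} and \ref{temp}, and Section 6 treats $L^2(G)$.

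\section{Langlands Parameters and Howe Duality}
\subsection{Setting}
Let $W$ be the symplectic space of dimension $2n$ and $V$ the quadratic space of signature $(p,q)$. Put $\kappa=\frac m2-n$. When $m\geq2n+1$, the small entries are the $x\in\kappa+\mb Z$ with $|x|\leq\kappa-1$. The group $G'=O(V)$ acts linearly in the Schr\"odinger model, and $K'=O(p)\times O(q)$. Lie algebras are complex, and $\f g=\f k\oplus\f p^+\oplus\f p^-$.

After complexification, $W=W^+\oplus W^-$ with $W^+$ the standard representation of $U(n)$, and $V=V^+\oplus V^-$ with dimensions $p$ and $q$. Then
$$\mc P=\mc P_{p,q}=S(W^+\otimes V^+\oplus W^-\otimes V^-),$$
with the action of $K$ twisted by $\det^{(p-q)/2}$. To treat both groups together, we let $(U,U')$ stand for $(W,V)$ or $(V,W)$, and write $G(U)$, $K(U)$ and $\mc P(U,U')$.

We use the following results.

\medskip\noindent
{\bf (A)} The irreducible quotients of $\mc P$ for $G$ and for $G'$ are matched by a bijection $\theta$, and $\pi\otimes\theta(\pi)$ is a quotient of $\mc P$ \cite{howe}. The smooth oscillator representation has the same irreducible quotients \cite{bs}. If $\kappa>0$, then $\theta$ adjoins to the infinitesimal character the entries $\kappa-1,\kappa-2,\dots$ that are nonnegative \cite{pr}.

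\medskip\noindent
{\bf (B)} The $\mu$-isotypic component of $\mc P$ for $K(U)$ is generated, under the Lie algebra of $G(U')$, by its polynomials of lowest degree. This degree differs from $\sum|\mu_i|$ by an amount bounded in terms of $n$ and $m$ \cite{howe,kav}.

\medskip\noindent
{\bf (C)} Occurrence persists when $(p,q)$ is replaced by $(p+1,q+1)$, or $n$ by $n+1$ \cite{ku}. For irreducible $\sigma$ of $O(p,q)$, let $n(\sigma)$ be the least $n$ for which $\sigma$ occurs. Let $m_t(\pi)$ be the least $p+q$ with $p-q=t$ for which $\pi$ occurs. By \cite[\S7]{sz},
$$n(\sigma)+n(\sigma\otimes\det)=m,\qquad \min_{t_1\neq t_2}\big(m_{t_1}(\pi)+m_{t_2}(\pi)\big)=4n+4 .$$
Here $t_1,t_2$ range over any one residue class modulo $4$ of the parity of $m$.

\subsection{Blocks with a Large Entry}
Let $\beta$ be a block with $d$ entries, the first of which is $a$. Let $W_\beta$ have dimension $2n-2d$ and let $V_\beta$ have signature $(p,q)-\sig\beta$, when these spaces exist. The pair $(W_\beta,V_\beta)$ has the same $\kappa$ as $(W,V)$. Let $\pi_0$ be an irreducible representation of $G(U_\beta)$. We write $a\gg0$ if ${\rm Re}\,a$ exceeds a bound depending on $n$, $m$ and the remaining entries of $\beta$ and $\pi_0$. The symbol $O(1)$ denotes a quantity bounded in terms of the same data.

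For $a\gg0$ we define a representation $\beta\star\pi_0$ of $G(U)$. If $\beta$ is real or complex, it is the unique irreducible submodule of $\Ind(\beta^\vee\otimes\pi_0)$.

If $\beta=(a,\pm)$, let $\f q=\f l+\f u$ be the stabilizer of an isotropic line $\ell\subset U^\pm$, and let $S$ be the number of compact roots in $\f u$. Then $\beta\star\pi_0$ is the cohomologically induced module $\mc R^S_{\f q}(Z)$, where
$$Z^\#=Z\otimes\wedge^{top}\f u=\mb C_A\otimes\pi_0\otimes\xi .$$
The weight $A=a+O(1)$ of the circle acting on $\ell$ is chosen so that the new entry is $a$. The character $\xi$ is trivial for $U=W$. For $U=V$ it is $\det$ on $O(V_\beta^\pm)$ and trivial on $O(V_\beta^\mp)$.

The next two facts are the usual compatibilities of the Langlands classification with induction in the good range and with translation to a wall. See \cite{sv,vo84}, \cite[Ch.~VII, VIII, XI]{kv}, and \cite[\S3]{paul} for the disconnected group $O(p,q)$.

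\medskip\noindent
{\bf (L)} Fix $\lambda_0$ and let $a\gg0$. Each irreducible representation of $G(U)$ with infinitesimal character $(a,\lambda_0)$ is $\beta\star\pi_0$ for exactly one pair $(\beta,\pi_0)$, and each $\beta\star\pi_0$ is irreducible. For $U=W$, its blocks are $\beta$ and the blocks of $\pi_0$. If $\beta$ is imaginary, the real blocks are multiplied by $\sgn$; this twist comes from $\wedge^{top}(\f u\cap\f p)$. For $U=V$, we have $(\beta\star\pi_0)\otimes\det=\beta\star(\pi_0\otimes\det)$.

\medskip\noindent
{\bf (T)} Let $\pi$ be irreducible. Among its entries and their negatives, let $a$ be the largest in its class modulo $\mb Z$. Then $\pi$ is the Zuckerman translate of an irreducible $\pi'$ whose parameter is obtained by changing $a$ to $a+1$ in one block. The type of that block and all other blocks are unchanged. In particular, $\pi\subset\pi'\otimes W$ and $\pi'\subset\pi\otimes W$.

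\subsection{Growth of $K$-types}
A point of the associated variety $AV(\pi)\subset\f p^*$ is a pair of symmetric matrices $(X^+,X^-)$, namely its restrictions to $\f p^+$ and $\f p^-$.

\begin{lem}\label{av}
$\rk^\pm(\pi)$ is the largest rank of $X^\pm$ on $AV(\pi)$.
\end{lem}
Proof: Let $r$ be the largest rank of $X^+$. The ring $R_r$ of functions on symmetric matrices of rank at most $r$ has $K$-types $(2\nu_1,\dots,2\nu_r,0,\dots,0)$. The module $\gr\pi$ has a finite filtration by quotients of modules $\tau\otimes R_r\otimes S(\f p^-)$, with $\tau$ a $K$-type. So $\mu_{r+1}$ is bounded above.

The principal $r\times r$ minor $\Delta$ does not vanish on $AV(\pi)$. Hence some vector in some $K$-type $\tau$ of $\gr\pi$ is killed by no power of $\Delta$. Thus $\pi$ contains a constituent of $\tau\otimes(2N,\dots,2N,0,\dots,0)$, with $r$ nonzero entries, for every $N$. So $\mu_r$ is unbounded above. The proof for $\rk^-$ is the same. Q.E.D.

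\section{Representations with Small Infinitesimal Character}
Whenever the integrals converge weakly, let $\mc E(\pi)\subset\Hom_{\f g,K}(\mc P,\pi)$ be the span of the maps
$$x\mapsto\int_G(\omega_{p,q}(g)x,y)\,\pi(g^{-1})u\,dg\qquad(y\in\mc P,\ u\in\pi).$$
It is a $(\f g',K')$-module.

\begin{thm}\label{small}
Let $m\geq2n+1$, and let every entry of $\pi$ be small. The following are equivalent.
\begin{enumerate}
\item[(a)] $\pi$ occurs in $\omega_{p,q}$.
\item[(b)] $\rk^+(\pi)\geq2n-q$ and $\rk^-(\pi)\geq2n-p$.
\item[(c)] $\mc E(\pi)\neq0$.
\end{enumerate}
\end{thm}
Clearly (c) implies (a). We may assume $n\geq1$, so that $\kappa\geq1$.

\subsection{Functions on $U(2n)/O(2n)$}
We prove that (b) implies (c). Integration against a degenerate principal series is the doubling method, used for such questions by Kudla and Rallis; see \cite{sz}.

Let $\Lambda$ be the matrix coefficient of the constant polynomial in $\omega$. For $H_1\geq\dots\geq H_n\geq0$ we have $|\Lambda(k_1\exp H\,k_2)|^2=\prod{\rm sech}\,H_i$. There is a $K\times K$-equivariant open dense embedding of $Sp(n,\mb R)$ in $\mc S=U(2n)/O(2n)$. The regular functions on $\mc S$ form $\mc O=\oplus C_\lambda$, where $\lambda$ runs over the even highest weights of $U(2n)$. By \cite[Theorem 1.2]{he} (see also \cite{kr}),
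\begin{equation}\label{window}
\mc M_{p,q}=\Lambda^p\overline\Lambda^q\bigoplus C_\lambda ,
\end{equation}
the sum being over those $\lambda$ with at most $p$ positive and at most $q$ negative coordinates. Our labelling of the $C_\lambda$ is dual to that of \cite{he}. Right translation by $K$ acts on $\mc O$ through a diagonal block $U(n)\subset U(2n)$. So the right $K$-types $\mu$ of $\Lambda^p\overline\Lambda^qC_\lambda$ satisfy
\begin{equation}\label{branch}
\lambda_i\geq\mu_i-\tfrac{p-q}2\geq\lambda_{i+n}.
\end{equation}

Put
$$I^+=\bigcup_N\Lambda^{-N}\mc M_{p+N,q},\qquad I^-=\bigcup_N\overline\Lambda^{-N}\mc M_{p,q+N},\qquad I=\bigcup_N|\Lambda|^{-2N}\mc M_{p+N,q+N}.$$
By the Leibniz rule, these are $(\f g,K)$-modules under right translation. By (\ref{window}), $I=\Lambda^p\overline\Lambda^q\mc O$ and $I^+\cap I^-=\mc M_{p,q}$. The $\lambda$ in $I/I^+$ have $\lambda_{2n-q}<0$, and those in $I/I^-$ have $\lambda_{p+1}>0$.

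Assume (b). If $q\geq2n$, then $I/I^+=0$. Otherwise $1\leq 2n-q\leq n$, and (\ref{branch}) shows that $\mu_{2n-q}$ is bounded above on $I/I^+$. In both cases $\pi$ is not a subquotient of $I/I^+$. In the same way it is not a subquotient of $I/I^-$. Since $I/\mc M_{p,q}$ embeds in $I/I^+\oplus I/I^-$, it has no nonzero map to $\pi$.

The entries of $\pi$ have absolute value at most $\kappa-1$. Hence its $K$-finite coefficients are bounded by a polynomial in $H$ times $\exp((\kappa-1)\sum H_i-\rho(H))$, where $\rho_i=n+1-i$ \cite{cm}. Multiplying by $|\Lambda|^m$ and the Haar density gives at most a polynomial times $\exp(-\sum iH_i)$. So for $u\neq0$ in $\pi$,
$$F\mapsto\int_GF(g)\pi(g^{-1})u\,dg$$
is a well defined $(\f g,K)$-map $I\to\pi$. It is nonzero because $\mc O$ is dense in $C(\mc S)$. Therefore it is nonzero on $\mc M_{p,q}$, which proves (c).

\subsection{The Moment Maps}
We prove that (a) implies (b). Let $\sigma=\theta(\pi)$. The first step is the known bound on $AV(\sigma)$; compare \cite{lm,zhu}.

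View $\mc P$ as the polynomials on pairs $(A,B)$ of matrices of sizes $p\times n$ and $q\times n$. For the filtration by degree, the symbols of $\f p^+$, $\f p^-$ and $\f p'$ are the entries of $A^tA$, $B^tB$ and $AB^t$. Now $\sigma$ is a quotient of the $(\f g,K)$-coinvariants of $\mc P\otimes\pi^\vee$. Give $\pi^\vee$ a good filtration with steps of length two. Then $\gr\sigma$ is a quotient of
$$\big(\mb C[A,B]\otimes_{S(\f p)}\gr\pi^\vee\big)^K .$$
This module is finitely generated over the $GL(n)$-invariants, and these are generated by the entries of $AB^t$. Hence every point of $AV(\sigma)$ has the form
\begin{equation}\label{moment}
AB^t\qquad\mbox{with}\qquad(A^tA,B^tB)\in AV(\pi^\vee).
\end{equation}

We claim that some point of $AV(\sigma)$ has rank $n$. Let $l$ be the dominant representative of the infinitesimal character of $\sigma$, and let $\f m\subset\f g'$ be its centralizer. By (A), the entries of $l$ and their negatives take exactly the values $\kappa-1,\kappa-2,\dots,1-\kappa$. A principal nilpotent element $e$ of $\f m$ has one Jordan block on each eigenspace of $l$ in $V$ with nonzero eigenvalue. On the kernel of $l$ it has one block if $m$ is odd and two if $m$ is even. So $e$ has $2\kappa$ blocks, and its rank is $m-2\kappa=2n$.

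Let $L$ be the simple module of highest weight $l-\rho$. Its annihilator is the unique maximal ideal with infinitesimal character $l$ \cite[8.5.8]{dix}, so it contains ${\rm Ann}\,\sigma$. The Verma module of $\f m$ with this highest weight is simple. It is therefore the top layer of $L$ for the grading by $l$. Passing to graded modules, its associated variety lies in $AV(L)$, and it contains a principal nilpotent element of $\f m$. So the variety of ${\rm Ann}\,\sigma$ contains an element of rank $2n$. That variety is the closure of one orbit, which meets $AV(\sigma)$ \cite[Theorem 8.4]{vo91}. A point $AB^t$ of $\f p'$ has rank $2\,{\rm rank}(AB^t)$ on $V$. This proves the claim.

For such a point, both $A$ and $B$ in (\ref{moment}) have rank $n$. The radical of an $n$-dimensional subspace of the quadratic space $\mb C^p$ has dimension at most $p-n$. Thus ${\rm rank}\,A^tA\geq2n-p$, and likewise ${\rm rank}\,B^tB\geq2n-q$. Since $\rk^\pm(\pi^\vee)=\rk^\mp(\pi)$, Lemma \ref{av} gives (b). Q.E.D.

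\section{Removing a Large Block}
\subsection{Translation Functors}
Normalize the Casimir element $C$ of $G(U)$ to act by $|\lambda|^2-|\rho|^2$. For a module $M$, let $x_U=\frac12(C_{M\otimes U}-C_M\otimes1)$ on $M\otimes U$, and let $T_cM$ be its generalized eigenspace for $c$. Changing an entry $y$ to $y+1$ corresponds to $c=y+\hf$. In terms of the split Casimir operators $\Omega_U$,
$$x_W=\Omega_W+n+\hf,\qquad x_V=\Omega_V+\tfrac{m-1}2 .$$

\begin{lem}\label{trans}
If $\pi$ has finite length and $c\neq\kappa-\hf$, then
$$\Hom_{\f g,K}(\mc P,T_c\pi)\cong T_c\,\Hom_{\f g,K}(\mc P,\pi)$$
as $\f g'$-modules.
\end{lem}
Proof: Let $v_\alpha$ be an orthonormal basis of the complexified $V$, and let $w_i,w^i$ be bases of $W$ with $\langle w_i,w^k\rangle=\delta_{ik}$. The Weyl algebra acts on $\mc P$ by operators $a_\alpha(w)$ with $[a_\alpha(w),a_\gamma(w')]=\delta_{\alpha\gamma}\langle w,w'\rangle$. Define $D:\mc P\otimes W\to\mc P\otimes V$ and $D':\mc P\otimes V\to\mc P\otimes W$ by
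$$D(f\otimes w)=\sum_\alpha a_\alpha(w)f\otimes v_\alpha,\qquad D'(f\otimes v_\alpha)=\sum_ia_\alpha(w_i)f\otimes w^i .$$
They are equivariant for both groups. Write each product of two generators as half the anticommutator plus half the commutator. The anticommutators give the actions of $\f g$ and $\f g'$. They contribute $\Omega_W$ to $D'D$ and $-\Omega_V$ to $DD'$, and the commutators contribute $\frac m2$ and $-n$. Therefore
$$D'D=\kappa-\hf+x_W,\qquad DD'=\kappa-\hf-x_V .$$

Precomposition with $D'$ and $D$ gives maps in both directions between
$$\Hom(\mc P\otimes W,\pi)=\Hom(\mc P,\pi\otimes W)\quad\mbox{and}\quad\Hom(\mc P\otimes V,\pi)=\Hom(\mc P,\pi)\otimes V .$$
The first identification turns $x_W$ into $-x_W$, and the second preserves $x_V$. So the two composites are $\kappa-\hf-x_W$ and $\kappa-\hf-x_V$. They are invertible on the generalized eigenspaces for $c$, which are therefore isomorphic. Q.E.D.

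\begin{cor}\label{move}
Let $m\geq2n+1$, and let $a,\pi,\pi'$ be as in (T), with $a$ large. Then $\pi$ occurs in $\omega_{p,q}$ if and only if $\pi'$ does. They have the same signature.
\end{cor}
Proof: We have $\pi'\subset T_{a+1/2}\pi$ and $\pi\subset T_{-a-1/2}\pi'$. Either $a\notin\kappa+\mb Z$ or $a\geq\kappa$. So neither index equals $\kappa-\hf$, and Lemma \ref{trans} applies in both directions. Only a large block has changed, and it is still large and of the same type. Q.E.D.

\subsection{Real and Complex Blocks}
In this subsection and the next, $U$ is either $W$ or $V$, and there is no restriction on $\kappa$.

\begin{lem}\label{desc}
Let $a\gg0$. If $\beta\star\pi_0$ is a quotient of $\mc P(U,U')$, then $U'_\beta$ exists and $\pi_0$ is a quotient of $\mc P(U_\beta,U'_\beta)$.
\end{lem}
Proof for real and complex $\beta$: We use an archimedean form of Kudla's filtration \cite{ku,mo}. Let $P=GL(X)G(U_\beta)N$ be the stabilizer of a real isotropic subspace $X\subset U$ of dimension $d\leq2$. By (A) and Frobenius reciprocity, there is a nonzero continuous $P$-map
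$$\Phi:\omega^\infty(U,U')\to\beta^\vee\hat\otimes\pi_0 ,$$
up to a character of $GL(X)$ independent of $a$.

In the mixed model, $\omega^\infty(U,U')$ consists of Schwartz functions $\phi(T)$ on $\Hom(X,U')$ with values in $\omega^\infty(U_\beta,U')$. An element $h\in GL(X)$ acts by $\phi(Th)$ times a fixed character, and $G(U_\beta)$ acts on the values. One subgroup of $N$ acts by the characters attached to the Gram matrix of $T$. The quotient $\Hom(U_\beta,X)$ acts at $T$ through the subspace $U_\beta\otimes T(X)$ of the Heisenberg group.

Suppose the conclusion fails. On the open set of injective $T$, the Gram map is a submersion. There $\Phi$ factors through restriction to the manifold $\Omega$ of injective $T$ with isotropic image, which is empty if $U'_\beta$ does not exist. Using local sections of the action of $G(U')$ on $\Omega$, we may make the subspace $U_\beta\otimes T(X)$ locally constant. Its coinvariants in $\omega^\infty(U_\beta,U')$ are $\omega^\infty(U_\beta,U'_\beta)$. So $\Phi$ factors locally through $C_c^\infty(\Omega)\hat\otimes\omega^\infty(U_\beta,U'_\beta)$, and it must vanish there.

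Fix a suitable vector in $\omega^\infty(U_\beta,U')$ and a functional on $\pi_0$. We obtain a nonzero $GL(X)$-equivariant tempered distribution with values in $\beta^\vee$, supported on the noninjective $T$. It has finite order for a Hilbert norm on $\beta^\vee$.

On the jets of order $k$ at $T=0$, a scalar $t>0$ acts by $t^{k+O(1)}$. On $\beta^\vee$ it acts by $t^{-a+O(1)}$. Since $k\geq0$ and $a\gg0$, the support is not $\{0\}$. So $d=2$, and the support meets the locus of rank one.

That locus fibers over the projective line by $T\mapsto\ker T$, with normal space $\Hom(\ker T,U'/T(X))$. The leading transversal symbol, of order $k$ say, gives a nonzero map $\Ind_B^{GL(2)}E\to\beta^\vee$. Here $B$ is the upper triangular group, its unipotent radical acts trivially on $E$, and ${\rm diag}(t,1)$ acts on $E$ by $t^{k+O(1)}$. By duality and Frobenius reciprocity, $\beta$ has a Jacquet exponent with first coordinate $-k+O(1)$. But the only normalized exponent of the discrete series $\beta$ is $(a,b)$. This is a contradiction. Q.E.D.

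\subsection{Imaginary Blocks}
Proof of Lemma \ref{desc} for imaginary $\beta$: By symmetry take $\beta=(a,+)$. Put $\pi=\beta\star\pi_0$ and $\mc P_0=\mc P(U_\beta,U'_\beta)$, with $\mc P_0=0$ if $U'_\beta$ does not exist.

The bottom layer of $\pi$ contains a $K(U)$-type with one coordinate $a+O(1)$ and the others $O(1)$ \cite[Theorem 5.80]{kv}. By (B), some map $\mc P\to\pi$ is nonzero in degree at most $a+O(1)$. Hence $\Hom(\mc P_\tau,\pi)\neq0$ for a $K(U')$-isotypic component $\mc P_\tau$ with
\begin{equation}\label{tau}
\textstyle\sum|\tau_i|\leq a+O(1).
\end{equation}
There is a spectral sequence \cite[Theorem 5.120]{kv}
$${\rm Ext}^r_{\f l,L\cap K(U)}(H_t(\f u,\mc P_\tau),Z^\#)\Longrightarrow{\rm Ext}^{r+t-S}(\mc P_\tau,\pi).$$
Only the part of $H_t(\f u,\mc P_\tau)$ of weight $A$ contributes. We will show that this part is zero for $t\neq S$. For $t=S$ we will show that it has an exhaustive filtration whose quotients are sums of direct summands of $\mc P_0\otimes\xi$. The lemma follows from these two statements.

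Write
$$\mc P=\mb C[z]\otimes\mb C[w]\otimes\mc P(U_\beta,U').$$
The variables $z$ span $\ell\otimes U'^+$ and have weight $1$. The variables $w$ span $\ell^*\otimes(U'^-)^*$ and have weight $-1$. The space $\ell\otimes U'$ acts by the operators $z$ and $\partial_w$. So $\f q$ and $K(U')$ preserve the filtration by degree in $w$.

Regard $\mb C[z]$ as the polynomials in $\zeta\in(U'^+)^*\subset U'$. On the graded module, $\ell\otimes u\in\f u$ acts at $\zeta$ by the Weyl algebra element $u\otimes\zeta$, for $u\in U_\beta$. If $U=W$, the center of $\f u$ acts by the quadratic form $(\zeta,\zeta)$.

Let $Y$ be the variety of isotropic lines in $(U'^+)^*$. It is a projective space or a quadric, homogeneous under $K(U')$. Let $R=\mb C[z]/(\zeta,\zeta)$. If $Y$ is empty, the weights in the homology are bounded above and there is nothing to prove. Otherwise the homology of the graded module is computed by the Koszul complex
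$$\mb C[w]\otimes\big(\wedge^\bullet U_\beta\otimes R\otimes\mc P(U_\beta,U')\big).$$
In weight $A$ and $w$-degree $k$, only the degrees $a+k+O(1)$ of $R$ appear. The expression in parentheses is then the complex of sections of a complex of homogeneous bundles on $Y$, whose terms have no higher cohomology.

The fiber at $\zeta$ is the Koszul complex of the isotropic space $U_\beta\otimes\zeta$ acting on $\mc P(U_\beta,U')$. This space is spanned by creation operators and by exactly $S$ annihilation operators. These are $W_\beta^-\otimes\zeta$ if $U=W$, and $V_\beta^+\otimes\zeta$ if $U=V$. Since $\zeta^\perp/\zeta\cong U'_\beta$, the homology of the fiber is $\mc P_0\otimes\xi$, in degree $S$ only. Thus the homology in degree $t$ is
$$\mb C[w]_k\otimes H^{S-t}(Y,\mc F_k).$$
Here $\mc F_k$ is a sum over $K(U'_\beta)$-types $\tau_0$. Each term is the irreducible bundle of weight $(a+k+O(1),\tau_0)$, tensored with the multiplicity space of $\tau_0$ in $\mc P_0\otimes\xi$.

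By Bott's theorem, each constituent of $H^i(Y,\mc F_k)$ with $i>0$ has its first two coordinates at least $a-O(1)$ in absolute value. This remains true after tensoring with $\mb C[w]$. Indeed, if $U'=V$, only $O(q)$ acts on $\mb C[w]$. If $U'=W$, the two coordinates are positive and $\mb C[w]$ is a polynomial representation. By (\ref{tau}), no such constituent is $\tau$.

So on $\mc P_\tau$ only $t=S$ survives, and the spectral sequence of the filtration degenerates. Each $H^0(Y,\mc F_k)$ is a sum of direct summands of $\mc P_0\otimes\xi$, as required. Q.E.D.

\subsection{A Counting Argument}
\begin{thm}\label{strip}
Let $m\geq2n+1$ and $a\gg0$. A representation $\beta\star\pi_0$ of $G$ occurs in $\omega_{p,q}$ if and only if $V_\beta$ exists and $\pi_0$ is a quotient of $\mc P(W_\beta,V_\beta)$.
\end{thm}
Proof: Fix the infinitesimal character $(a,\lambda_0)$. Let $\mc A$ be the finite set of occurring representations with this infinitesimal character. Let $\mc B$ be the set of pairs $(\beta,\pi_0)$ with the same entries for which $\pi_0$ is a quotient of $\mc P(W_\beta,V_\beta)$. By (L) and Lemma \ref{desc}, $\mc A$ lies in the image of $\mc B$ under $\star$. It suffices to prove $|\mc B|\leq|\mc A|$.

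Take $(\beta,\pi_0)\in\mc B$, with $\beta$ having $d$ entries. Put $\sigma_0=\theta(\pi_0)$, and let $\sigma=\beta\star\sigma_0$, a representation of $O(p,q)$. Apply Lemma \ref{desc} with $U=V$, for all symplectic spaces of dimension at most $2m$. It gives
$$n(\sigma)\geq n(\sigma_0)+d,\qquad n(\sigma\otimes\det)\geq n(\sigma_0\otimes\det)+d .$$
By (C), the left sides add up to $m$ and the right sides to $(m-2d)+2d$. So both are equalities, and $n(\sigma)\leq n$.

Thus $\sigma$ is a quotient of $\mc P$. By (A), the corresponding representation of $G$ lies in $\mc A$. By (A) and (L), this map $\mc B\to\mc A$ is injective. Q.E.D.

\section{Signature of Irreducible Representations}
\subsection{The Case $p+q\geq2n+1$}
We prove Theorem \ref{main}(1) by induction on the number of large blocks. If there are none, it is Theorem \ref{small}.

Otherwise choose a large entry $a$ as in (T). By repeated use of Corollary \ref{move}, we may assume $a\gg0$. Then $\pi=\beta\star\pi_0$ with $\beta$ large. By (L), $\pi_0^\flat=\pi^\flat$ and
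$$(p_\pi,q_\pi)=(p_{\pi_0},q_{\pi_0})+\sig\beta .$$
The two coordinates of $\sig\beta$ add up to $2d$. So the inequalities for $\pi$, $n$ and $(p,q)$ are the same as those for $\pi_0$, $n-d$ and $(p,q)-\sig\beta$. They force $V_\beta$ to exist, since $p_{\pi_0},q_{\pi_0}\leq2(n-d)$. Theorem \ref{strip} completes the induction. Q.E.D.

\subsection{The Case $p+q\leq2n$}
Put $m'=4n+2-m$ and $(p',q')=(2n+1-q,\,2n+1-p)$. The signatures relative to $m$ and $m'$ agree. By part (1), $\pi$ occurs in $\omega_{x,m'-x}$ exactly when $x$ lies in the interval
$$J=[\,2n-q_\pi,\ m'-2n+p_\pi\,].$$
The integers $x\equiv p'\pmod2$ correspond to the Witt towers $t\equiv p-q\pmod4$, and $x=p'$ corresponds to $t=p-q$. By (C), one of these towers has $m_t\leq2n+2\leq m'$. So $J$ contains an integer of the parity of $p'$.

If $\pi$ occurs in $\omega_{p,q}$, then (C) gives $m_t\geq m'+2$ for the other towers in the class. So $p'$ is the only such integer in $J$. Conversely, suppose that it is the only one. Then the other towers have $m_t\geq m'+2\geq2n+4$. The minimum in (C) must therefore involve $t=p-q$, and $m_{p-q}\leq4n+4-(m'+2)=m$.

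Hence $\pi$ occurs in $\omega_{p,q}$ if and only if $p'-2<2n-q_\pi$ and $p'+2>m'-2n+p_\pi$. These conditions say $q\geq q_\pi$ and $p\geq p_\pi$. Q.E.D.

\subsection{Signature of Tempered Representations}
Proof of Theorem \ref{temp}: Let $\pi_1$ be the limit of discrete series with blocks $(a_i,\eta_i)$, $i\leq j$. It is a translate of a discrete series with the same positive roots, and has the same associated variety. This variety is the $K_{\mb C}$-saturation of the linear forms on $\f p$ that vanish on the negative root spaces \cite{ya}. In such a form, $X^+_{ik}$ with $k\leq i$ is arbitrary if $\eta_i=1$ and zero if $\eta_i=-1$.

Let $z_i$ be the generic nullity of the leading $i\times i$ submatrix of $X^+$. Bordering by zeros raises the nullity by one. Bordering generically lowers it by one, unless it is already zero. Thus $z_i=\max(z_{i-1}-\eta_i,0)$, and so $z_j=\max_{i\leq j}h_i-h_j$. By Lemma \ref{av} and symmetry,
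$$\rk^+(\pi_1)=j+h_j-\max_{i\leq j}h_i,\qquad\rk^-(\pi_1)=j-h_j+\min_{i\leq j}h_i .$$
Note that $j\pm h_j$ is twice the number of small blocks of sign $\pm$.

In final data, a unitary complex block is never small. So $\pi^\flat$ is irreducibly induced from $\pi_1$ and some real blocks with entry $0$. The $K$-types $\mu$ of $\Ind(\chi\otimes\pi_2)$, for a character $\chi$ of $GL(1)$, are those that interlace a $K$-type $\mu^0$ of $\pi_2$, subject to one parity condition. They include $(N,\mu^0)$ and $(\mu^0,-N)$ for large $N$ of suitable parity. Hence each small real block raises both $\rk^+$ and $\rk^-$ by one.

The real and complex blocks, small or large, therefore contribute $(n-v,n-v)$ in all. Adding the large imaginary blocks gives the formula. Q.E.D.

\section{An Orthogonal Decomposition of $L^2(\meta)$}
In this section $m\geq2n+1$. Coefficients of Schwartz vectors in $\omega_{p,q}$ are bounded by $|\Lambda|^m$ times continuous seminorms \cite[\S4.3]{he}. So they lie in Harish-Chandra's Schwartz space, and $\mc E(\pi)$ is defined for all tempered $\pi$.

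\subsection{Discrete Series}
By the Schur orthogonality relations, a discrete series $\pi$ is a subrepresentation of $\omega_{p,q}$ if and only if $\mc E(\pi)\neq0$. In that case $\mc E(\pi)$ is dual to $\theta(\pi)$. Corollary \ref{dscor} thus follows from Theorems \ref{main}, \ref{temp} and the next result.

\begin{thm}\label{ds}
If a discrete series $\pi$ occurs in $\omega_{p,q}$, then $\mc E(\pi)\neq0$.
\end{thm}
Proof: Let $m=2n+1$. By \cite[Corollary 1.1]{he}, $\pi$ is a subrepresentation of some $\omega_{p_1,m-p_1}$ with $p_1\equiv p\pmod2$. By Theorem \ref{main}, $p_1=p$.

Now let $\kappa\geq1$. Fix the signs $\eta_i$ of $\pi$, and write $\pi_{\bf a}$ for the discrete series with these signs and entries ${\bf a}=(a_1<\dots<a_n)$. Theorems \ref{main} and \ref{temp} give $p\geq2v_+$ and $q\geq2v_-$. Take the $\theta$-stable parabolic subalgebra of $\f g'$ with Levi subgroup
$$U(1)^n\times SO_0(p-2v_+,\,q-2v_-),$$
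whose circles are ordered as the $a_i$ are, the $i$-th lying in $O(p)$ if $\eta_i=1$ and in $O(q)$ otherwise. Let $A({\bf a})$ be the module of $SO_0(p,q)$ cohomologically induced from a character in the middle degree, with infinitesimal character $({\bf a},\kappa-1,\dots)$. It may be zero.

Li \cite{li} proved that for sufficiently regular ${\bf a}$, the representation $\pi_{\bf a}$ occurs discretely in $\omega_{p,q}$ and its lift is an extension to $O(p,q)$ of a sum of conjugates of $A({\bf a})$. So for such ${\bf a}$:
\begin{quote}
$(*)$ On $SO_0(p,q)$, $\mc E(\pi_{\bf a})$ is a sum of one or more $O(p,q)$-conjugates of $A({\bf a})$.
\end{quote}

Any ${\bf a}$ is reached from a sufficiently regular one by steps ${\bf a}\to{\bf a}-e_i$ through discrete series parameters. Put $c=\hf-a_i<0$. Cohomological induction commutes with tensoring by $V$. The composition factors of $V$ under the parabolic subalgebra give the eigenvalues $\hf\pm a_k$ and $\kappa-\hf$ of $x_V$, and only one of these is $c$. So $T_cA({\bf a})=A({\bf a}-e_i)$. The same holds in the other cohomological degrees, which therefore remain zero. Similarly $T_c\pi_{\bf a}=\pi_{{\bf a}-e_i}$.

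Coefficients of a discrete series are bounded by a multiple of $e^{-\rho(H)-\delta H_1}$ for some $\delta>0$. Those of $W$ are bounded by a multiple of $e^{H_1}$. Since $\kappa\geq1$, the integrals defining $\mc E(\pi_{\bf a}\otimes W)$ converge. The maps $D,D'$ commute with $G$, and their adjoints preserve polynomials. Precomposition with them therefore takes averages of finite rank maps to averages of finite rank maps. So the proof of Lemma \ref{trans} applies to $\mc E$ and gives
$$\mc E(T_c\pi_{\bf a})\cong T_c\,\mc E(\pi_{\bf a}).$$
Hence $(*)$ holds for all ${\bf a}$.

Let $\pi=\pi_{\bf a}$, and let ${\bf a}^\flat$ consist of its small entries. Remove the signatures of the large blocks from $(p,q)$. For the resulting pair, $\pi^\flat$ satisfies condition (b) of Theorem \ref{small}. So $\mc E(\pi^\flat)\neq0$, and $A({\bf a}^\flat)\neq0$ by $(*)$.

The large entries are distinct and at least $\kappa$, while all entries of the infinitesimal character of $A({\bf a}^\flat)$ are at most $\kappa-1$. By induction in stages, $A({\bf a})$ is thus induced from $A({\bf a}^\flat)$ in the good range. Such induction takes nonzero modules to nonzero modules \cite[Ch.~VIII]{kv}. Now $(*)$ gives $\mc E(\pi)\neq0$. Q.E.D.

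\subsection{The Closure of $\mc M_{p,q}$}
Proof of Theorem \ref{l2}: The space $cl(\mc M_{p,q})$ contains the coefficients of all Schwartz vectors, so it is invariant under $G\times G$. By the Plancherel theorem \cite{wa}, it is the part of $L^2(G)_m$ carried by the set of $\pi$ with $\mc E(\pi)\neq0$. Every such $\pi$ occurs, and so satisfies the inequalities of Theorem \ref{main}(1). It remains to prove the converse almost everywhere.

Almost every tempered $\pi$ is $\Ind(\delta\otimes\pi_0)$, with $\delta$ a tempered representation of $GL(d,\mb R)$ and $\pi_0$ a discrete series of $Mp(n-d,\mb R)$. Suppose that $\pi$ satisfies the inequalities. By Theorem \ref{temp}, $\pi_0$ satisfies them for $(p-d,q-d)$. By Theorems \ref{main} and \ref{ds}, some $F_0\in\mc M_{p-d,q-d}$ pairs nontrivially with $\pi_0$.

Use the mixed model of Section 4.2 with $U=W$ and $\dim X=d$. Let $x,y$ have compact support in the set of injective $T$. Fourier inversion on the center of $N$, and then on the quotient, gives
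$$\int_N(\omega_{p,q}(u)x,y)\,du=\int_\Omega(\bar x(T),\bar y(T))\,d\nu(T).$$
Here $\nu$ is a smooth positive measure, and $\bar x(T)$ is the image of $x(T)$ in the coinvariants $\omega^\infty_{p-d,q-d}$. Every compactly supported smooth section on $\Omega$ has the form $\bar x$.

The group $GL(X)$ acts freely and properly on $\Omega$, and the space of coinvariants depends only on $T(X)$. So we can choose $x,y$ such that $F(g)=(\omega_{p,q}(g)x,y)$ satisfies
$$\int_NF(u\,h\,g_0)\,du=\varphi(h)F_0(g_0)\qquad(h\in GL(X),\ g_0\in Mp(n-d,\mb R)),$$
where $\varphi$ is a bump function supported as close to the identity as we wish.

In the compact picture, $\int F(g)\pi(g^{-1})dg$ has a continuous kernel on $K\times K$. Its value at the identity is the Fourier transform of $\varphi\otimes F_0$, times a power of the modular character, at $\delta\otimes\pi_0$. This is nonzero. Since $\mc P$ is dense in the Schwartz vectors, $\mc E(\pi)\neq0$. Q.E.D.

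\subsection{A Conjecture of He and a Remaining Question}
Conjecture 1 of \cite{he} says that $\pi$ occurs if and only if its matrix coefficients are locally uniform limits of those of the oscillator representation. The ``if'' part fails. Take $n=1$ and $(p,q)=(3,1)$. By Theorem \ref{l2}, $\omega_{3,1}$ weakly contains all unitary principal series of $SL(2,\mb R)$, and hence both limits of discrete series. The antiholomorphic limit has signature $(0,1)$. By Theorem \ref{main} it does not occur, since $q<2$.

For nontempered $\pi$ we have no closed formula for $\rk^\pm(\pi^\flat)$ in terms of the Langlands parameter. By Lemma \ref{av}, these two integers are read from an associated variety, which for linear groups can be computed by the algorithm of \cite{avo}. Theorem \ref{small} shows that any occurrence criterion must determine them. We also leave open the identification of $\theta(\pi)$ for general $\pi$. For discrete series and $m\geq2n+2$, its restriction to $SO_0(p,q)$ is described by $(*)$.

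\end{document}
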